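\documentclass[preprint,12pt,leqno]{elsarticle}
\usepackage{amsmath,amssymb,amsthm,enumerate,booktabs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\GO}{\mathrm{GO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bC}{\mathbf C}
\newcommand{\bH}{\mathbf H}
\newcommand{\bL}{\mathbf L}

\begin{document}
\begin{frontmatter}
\title{The distribution of a product of random conjugates in a finite classical group}
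\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a finite quasisimple classical group of dimension $n$, and define the support of an element to be the codimension of its largest eigenspace. The subspaces moved by random conjugates of given elements can span the natural module only if the supports have sum at least $n$. We prove that the product of these conjugates is almost uniformly distributed as soon as the sum exceeds $n$ by a bounded multiple of the largest support. Thus the random walk defined by any conjugacy class of support $\nu$ has mixing time $n/\nu+O(1)$, uniformly in the field, and has a cutoff whenever $n/\nu\to\infty$. We also show that $|\chi(g)|/\chi(1)\le\chi(1)^{-\nu/(n+C\nu)}$ for all irreducible characters $\chi$ and all $g$ of support $\nu$. This gives the optimal constant in the character bound of Larsen and Tiep when $\nu=o(n)$. For general linear and unitary groups we obtain the optimal constant for elements of large support as well.
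\end{abstract}

\begin{keyword}
finite classical group, conjugacy class, character bound, mixing time, cutoff, Wall form
\end{keyword}
\end{frontmatter}

\section{Introduction}\label{S:intro}

Let $x_1,\dots,x_k$ be isometries of an $n$-dimensional classical space over a finite field, and let $\nu_i$ be the dimension of the image of $1-x_i$. If $\sum\nu_i$ is much less than $n$, then $x_1\cdots x_k$ has a large fixed point space, unlike most isometries. If $\sum\nu_i=n$ and the $x_i$ are chosen at random from given conjugacy classes, then one expects the images to have a good chance of spanning the space. For two non-degenerate subspaces this was proved by Glasby, Niemeyer and Praeger~\cite{GNP}, and their estimate was completed and sharpened in~\cite{GIM}. We show that, with a little room to spare, spanning has a far stronger consequence: the product behaves like a uniformly random element of the group.

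The estimates of~\cite{GNP} were made for recognition algorithms, which use elements with large fixed point spaces in place of random generators of a classical group, see~\cite{GNP26,PSY}. How many conjugates of such an element are needed to imitate a random element is also a basic question about random walks. For symmetric groups it was answered by Diaconis and Shahshahani~\cite{DS} for transpositions, and by Berestycki and \c Seng\"ul~\cite{BS} for all classes moving $o(n)$ points. These walks have a \emph{cutoff}: the distance to the uniform distribution falls from near $1$ to near $0$ during a negligible fraction of the mixing time. Hildebrand~\cite{Hil} proved in 1992 that random transvections mix in $\SL_n(q)$ after $n+O(1)$ steps. For arbitrary classes in classical groups, work of Gluck~\cite{Gluck}, Liebeck and Shalev~\cite{LS01,LS05} and others culminated in the theorem of Larsen and Tiep~\cite{LT}, which determines the mixing time up to a very large constant factor. We determine it up to an additive constant.

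Throughout, $G$ is a quasisimple group as in Table~\ref{tab1}; the last three columns are explained in Section~\ref{S:notation}. The \emph{support} of a matrix is the codimension of its largest eigenspace over the algebraic closure of the field.

\begin{table}[!ht]
\caption{The groups considered. In the orthogonal case $n\ge7$, and $q$ is odd if $n$ is odd.}
\centering
\begin{tabular}{llllr}
\toprule
Case & $G$ & $I$ & $E$ & $\eta$\\
\midrule
linear & $\SL_n(q)$ & $\GL_n(q)$ & $\F_q\times\F_q$ & $0$\\
unitary & $\SU_n(q)$ & $\GU_n(q)$ & $\F_{q^2}$ & $0$\\
symplectic & $\Sp_n(q)$ & $\Sp_n(q)$ & $\F_q$ & $1$\\
orthogonal & $\Omega^{(\pm)}_n(q)$ & $\GO^{(\pm)}_n(q)$ & $\F_q$ & $-1$\\
\bottomrule
\end{tabular}\label{tab1}
\end{table}

\begin{theorem}\label{T:main}
There are absolute constants $C,c>0$ with the following property. Let $g_1,\dots,g_k$ be non-central elements of $G$ with supports $\nu_1,\dots,\nu_k$, and put $N=\sum\nu_i$ and $\nu=\max\nu_i$. Choose $x_i\in g_i^G$ uniformly and independently, and let $\Delta$ be the total variation distance between the distribution of $x_1\cdots x_k$ and the uniform distribution, on either $G$ or $G/Z(G)$.
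\begin{enumerate}[{\rm (a)}]
\item If $N\ge n+C\nu$, then $\Delta\le q^{-c(N-n)}$.
\item If $N\le n-C$ and $\nu<n/2$, then $\Delta\ge1-q^{-c(n-N)^2}$.
\end{enumerate}
\end{theorem}

When all the $g_i$ equal $g$, the \emph{mixing time} $t_g(\eps)$ is the least $k$ for which $\Delta\le\eps$.

\begin{corollary}\label{C:cutoff}
For each $\eps\in(0,1)$ there is a constant $C_\eps$ such that
\[
|t_g(\eps)-n/\nu|\le C_\eps
\]
for every $G$ and every $g\in G$ of support $\nu\ge1$. In particular, every sequence of conjugacy class walks on simple classical groups whose mixing times tend to infinity has a cutoff, with a window of bounded length.
\end{corollary}

The theorem of Larsen and Tiep rests on their character bound
\begin{equation}\label{E:LT}
\frac{|\chi(g)|}{\chi(1)}\le\chi(1)^{-\sigma\nu/n},
\end{equation}
which holds for all $\chi\in\Irr(G)$ and all $g\in G$ of support $\nu$, where $\sigma$ is a very small positive absolute constant~\cite{LT}. The best that one can hope for as $n\to\infty$ is $\sigma=1-o(1)$. Indeed, $\SL_n(q)$ has an irreducible character of degree $(q^n-q)/(q-1)$ with value $(q^{n-\nu}-q)/(q-1)$ at unipotent elements of support~$\nu$. We attain this constant whenever $\nu=o(n)$.

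\begin{theorem}\label{T:char}
There is an absolute constant $C$ such that, for every $G$, every $g\in G$ of support $\nu$, and every $\chi\in\Irr(G)$,
\[
\frac{|\chi(g)|}{\chi(1)}\le\chi(1)^{-\nu/(n+C\nu)}.
\]
\end{theorem}

For general linear and unitary groups a different argument gives the optimal constant whenever $\nu/\log n\to\infty$.

\begin{theorem}\label{T:GL}
If $g$ is an element of support $\nu$ in $\GL_n(q)$ or $\GU_n(q)$, and $\chi$ is an irreducible character of this group, then
\[
\frac{|\chi(g)|}{\chi(1)}\le\chi(1)^{-(\nu-6\log_2n-11)/n}.
\]
\end{theorem}

In these two cases, therefore, even two factors suffice, provided that their supports are slightly more than complementary.

\begin{corollary}\label{C:two}
Fix $\eps>0$ and let $G$ be $\SL_n(q)$ or $\SU_n(q)$. Suppose that the supports of $g_1,\dots,g_k\in G$ have sum at least $(1+\eps)n$. Let the $x_i$ be independent random conjugates of the $g_i$ under $\GL_n(q)$ or $\GU_n(q)$, respectively. Then the total variation distance between the distribution of $x_1\cdots x_k$ and the uniform distribution on $G$ tends to $0$ as $n\to\infty$, uniformly in $q$, $k$ and the $g_i$.
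\end{corollary}

Bezrukavnikov, Liebeck, Shalev and Tiep~\cite{BLST} obtained sharp exponents for elements whose centraliser lies in a split Levi subgroup, in good characteristic, and weaker exponents for general elements were derived in~\cite{LST}. These bounds contain a factor that grows rapidly with $n$, so they are most effective when $q$ is large compared with $n$. The results above have no restriction on the field.

Mixing times are usually deduced from character bounds. We go in the other direction, and first bound the probability of each individual value of a product of $\lfloor n/\nu\rfloor$ conjugates. The argument is elementary. Like that of~\cite{GNP}, it estimates the chance that a random subspace of given isometry type meets a fixed subspace, but it also keeps track of the forms that Wall~\cite{Wall} attached to isometries. Our proof uses two deep results: the bound~\eqref{E:LT}, and the lower bounds for degrees in terms of character level due to Guralnick, Larsen and Tiep~\cite{GLT1,GLT2}. The idea of studying $\chi(g)$ through a product of about $n/\nu$ conjugates of $g$ comes from~\cite{LT}. Our use of high moments of characters is modelled on the ``level-$d$ inequalities'' of Boolean analysis, which Lifshitz and Marmor~\cite{LM} applied to characters of symmetric groups.

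We have not computed the constants $C$ and $c$. When $\nu$ is comparable with $n$, Theorem~\ref{T:char} says no more than~\eqref{E:LT}, and our methods leave the following question open.

\begin{problem}
Does~\eqref{E:LT} hold with $\sigma=1-o(1)$, as $n\to\infty$, for all elements of all the groups $G$ in Table~\ref{tab1}?
\end{problem}

Theorems~\ref{T:main} and~\ref{T:char} and Corollary~\ref{C:cutoff} are proved in Section~\ref{S:general}. Theorem~\ref{T:GL} and Corollary~\ref{C:two} are proved in Section~\ref{S:GL}.

\section{Notation and strategy for proving Theorem~\ref{T:main}}\label{S:notation}

All constants implied by $O(\cdot)$ are absolute. We use the following notation in order to treat the four cases of Table~\ref{tab1} together. Let $E$ be the ring in the table, put $Q=|E|$, and let $V=E^n$. Then $V$ carries a non-degenerate sesquilinear form $\beta$, linear in the first variable, with $\beta(w,v)=\epsilon\,\overline{\beta(v,w)}$. Here $\epsilon=-1$ in the symplectic case and $\epsilon=1$ otherwise. In the orthogonal case $\beta$ is the polar form of a quadratic form $\kappa$, and isometries are required to preserve $\kappa$. The isometry group of $V$ is $I$. Except in the linear case, $V$ is the natural module. In the linear case the bar interchanges the two factors of $E$, and $\beta(v,w)=\sum v_i\overline{w_i}$; thus $V$ is the direct sum of the natural module and its dual.

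For a finite $E$-module $W$ write $\dim W=\log_Q|W|$. This may be a half-integer in the linear case. For $W\le V$ we have $\dim W^\perp=n-\dim W$. The following facts are standard when $E$ is a field, and follow for $E=\F_q\times\F_q$ by considering the two components.
\begin{enumerate}[{\rm (F1)}]
\item The module $E^b$ has at least $Q^{b^2}/16$ ordered bases, and at most $16Q^{a(b-a)}$ free submodules of rank $a$.
\item A submodule of $E^b$ of codimension at most $\delta$ is the kernel of a homomorphism to $E^{\lfloor2\delta\rfloor}$. Hence there are at most $Q^{2\delta b}$ such submodules, and each contains a free module of rank $\max\{0,b-\lfloor2\delta\rfloor\}$.
\item There are $Q^{b\dim W}$ homomorphisms from $W$ to $E^b$.
\end{enumerate}
With $\eta$ as in Table~\ref{tab1}, define
\begin{equation}\label{E:phi}
\varphi(w)=nw-\frac{w^2}{2}+\frac{\eta w}{2},\quad\textup{so that}\quad
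\varphi(n-d)=\varphi(n)-\frac{d(d+\eta)}{2}.
\end{equation}
The order formulas show that $|I|/Q^{\varphi(n)}$ lies between two positive absolute constants. Also $|I:G|\le Q^2$ and $|Z(G)|\le Q$.

For $y\in I$ put $R_y=(1-y)V$. This is a free module, whose rank $r(y)$ is the rank of $1-y$ on the natural module, and $R_y^\perp=\ker(1-y)$. The \emph{Wall form}~\cite{Wall} of $y$ is the non-degenerate sesquilinear form $\omega_y$ on $R_y$ defined by
\begin{equation}\label{E:wall}
\omega_y((1-y)v,b)=\beta(v,b)\qquad\textup{for $v\in V$ and $b\in R_y$.}
\end{equation}
By~\eqref{E:wall}, the pair $(R_y,\omega_y)$ determines $y$. Writing $a=(1-y)v$ and $b=(1-y)w$ and expanding, we find that
\begin{equation}\label{E:wall2}
\omega_y(a,b)+\epsilon\,\overline{\omega_y(b,a)}=\beta(a,b)
\quad\textup{and}\quad
\omega_y(a,b)=-\epsilon\,\overline{\omega_y(yb,a)},
\end{equation}
and that $\omega_y(a,a)=\kappa(a)$ in the orthogonal case. We measure how far $y$ is from acting as a scalar on $R_y$ by
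\[
s(y)=\min_{\lambda\in\overline{\F}_q}\operatorname{rank}\big((y-\lambda)(y-1)\big),
\]
where the rank is computed on the natural module.

If $g\in G$ has support $\nu<n/2$, then only one eigenvalue $\lambda$ has an eigenspace of dimension $n-\nu$. Hence $\lambda$ lies in the ground field and defines a central element of $I$, and
\begin{equation}\label{E:scalar}
g=\lambda g_0\qquad\textup{where $g_0\in I$ and $r(g_0)=\nu$.}
\end{equation}
If moreover $1\le\nu\le n/10$, then $g^G=g^I$. For $g_0$ fixes pointwise a non-degenerate submodule of rank at least $n-2\nu$, whose isometry group centralises $g$ and maps onto $I/G$.

For functions on $G$ we use the norm $\|f\|^2=|G|^{-1}\sum_{y}|f(y)|^2$, and we write $\rho_\chi(g)=\chi(g)/\chi(1)$. Let the $x_i$ be as in Theorem~\ref{T:main} and put $f(y)=|G|\,\Prob(x_1\cdots x_k=y)$. Schur's lemma and the orthogonality relations give the usual identities
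\begin{equation}\label{E:fourier}
\begin{gathered}
\Ex\,\chi(x_1\cdots x_k)=\chi(1)\prod_i\rho_\chi(g_i),\\
\|f-1\|^2=\sum_{\chi\ne1}\chi(1)^2\prod_i|\rho_\chi(g_i)|^2,
\end{gathered}
\end{equation}
and $2\Delta\le\|f-1\|$.

The main step, Theorem~\ref{T:flat}, shows that $\|f\|\le Q^{O(\nu^2)}$ for a product of $\lfloor n/\nu\rfloor$ conjugates of one element of small support $\nu$. To prove it we remove the factors from a product $y$ one at a time. Removing a factor $x$ lowers $r(y)$ by $\nu$ only if $R_x\le R_y$ and $\omega_x$ is the restriction of $\omega_y$. If $s(y)$ is large, then the restriction of $\omega_y$ to a random subspace is almost a uniformly random form, so this step can be estimated with almost no loss. Partial products with $s(y)$ small are so rare that a crude estimate suffices for them. In Section~\ref{S:general} we show that a bounded number of further factors compensates for the term $Q^{O(\nu^2)}$.

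\section{Three counting lemmas}\label{S:count}

We fix a sufficiently large absolute constant $n_0\ge10$, and put $\gamma=(1-Q^{-n/4})^{-1}$. In particular $\gamma^n\le2$ for $n\ge n_0$. The first lemma is routine; compare~\cite[Section~2]{EJ}.

\begin{lemma}\label{L:embed}
Let $n\ge n_0$ and let $U\le V$ be free of rank $\nu\le n/10$. Then $I$ is transitive on the isometric embeddings $U\to V$, and their number is at least $\gamma^{-1}Q^{n\nu-\nu(\nu-\eta)/2}$.
\end{lemma}

\begin{proof}
Transitivity is Witt's theorem. In the linear case it is the elementary fact that a diagram $\F_q^\nu\hookrightarrow\F_q^n\twoheadrightarrow\F_q^\nu$ is determined up to $\GL_n(q)$ by its composite.

Choose the images of a basis of $U$ in turn, and suppose that $v_1,\dots,v_j$ have been chosen. The next vector $v$ must lie in a given coset of $W=\langle v_1,\dots,v_j\rangle^\perp$, and $|W|=Q^{n-j}$. Unless $\eta=1$, it must also have a prescribed value under a non-degenerate quadratic form over $\F_q$, namely $\beta(v,v)$ or $\kappa(v)$; here $q=Q^{(1-\eta)/2}$. A non-trivial Gauss sum for this form over the coset has absolute value at most $(|W||W^\perp|)^{1/2}=Q^{n/2}$. Finally, at most $2Q^{(n+j)/2}$ vectors $v$ fail to be independent of $v_1,\dots,v_j$. So the number of choices for $v$ is at least
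\[
Q^{n-j-(1-\eta)/2}-3Q^{(n+j)/2}\ge Q^{n-j-(1-\eta)/2}\big(1-3Q^{1-7n/20}\big).
\]
Now multiply these bounds for $0\le j<\nu$.
\end{proof}

\begin{lemma}\label{L:count}
Let $0\le r\le n$.
\begin{enumerate}[{\rm (a)}]
\item At most $16Q^{\varphi(r)}$ elements $y\in I$ have $r(y)=r$.
\item If $r/2<m\le r$, then at most $Q^{\varphi(r)-m^2/2+O(r)}$ of them have $s(y)=r-m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) There are at most $16Q^{r(n-r)}$ choices for $R=R_y$. By~\eqref{E:wall2} and the identity following it, two Wall forms on $R$ differ by a form that is skew-hermitian, symmetric or alternating, according as $\eta$ is $0$, $1$ or $-1$. There are $Q^{r(r+\eta)/2}$ such forms, and $r(n-r)+r(r+\eta)/2=\varphi(r)$.

(b) As $m>r/2$, the eigenvalue attaining the minimum in $s(y)$ is unique, and so lies in the ground field. Thus $y$ acts as a scalar $\lambda\in E$ on a free submodule $W\le R$ of rank $m$. (In the linear case $\lambda$ has the form $(\lambda_1,\lambda_1^{-1})$.) Either $\lambda=1$ or $1-\lambda$ is a unit, and by~\eqref{E:wall},
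\[
(1-\lambda)\omega_y(a,b)=\beta(a,b)\qquad\textup{for $a\in W$ and $b\in R$.}
\]
Suppose that $\lambda\ne1$. Given $\lambda$, $R$ and $W$, the difference of two possible Wall forms vanishes on $W\times R$, so it is a form on $R/W$ of the kind described in (a). By (F1), the number of such $y$ is at most $Q$ to the power
\[
r(n-r)+m(r-m)+\frac{(r-m)^2}{2}+O(r)=\varphi(r)-\frac{m^2}{2}+O(r).
\]
Suppose now that $\lambda=1$, so that $W\le R\le W^\perp$. Choosing a basis of $W$ one vector at a time shows that there are at most $16Q^{nm-m(m-1)/2-m^2}$ choices for $W$. There are then at most $16Q^{(r-m)(n-m-r)}$ choices for $R/W\le W^\perp/W$. The product of these numbers is $Q^{r(n-r)-m^2/2+O(r)}$, and we count the forms on $R$ as in (a).
\end{proof}

The third lemma bounds the probability that random vectors have a given Gram matrix under a Wall form. For a fixed integer $\nu\ge1$ define
\begin{equation}\label{E:alpha}
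\alpha(y)=\begin{cases}1+2Q^{-s(y)/8}&\textup{if $s(y)\ge16\nu$,}\\ Q^{\nu^2}&\textup{otherwise.}\end{cases}
\end{equation}
Note that $\alpha(y)\le Q^{\nu^2}$ in both cases.

\begin{lemma}\label{L:gram}
Let $y\in I$, let $0\le b\le\nu$, and let $M$ be a $b\times b$ matrix over $E$. The proportion of $(u_1,\dots,u_b)\in R_y^b$ such that $\omega_y(u_i,u_j)=M_{ij}$ for all $i,j$ is at most $\alpha(y)Q^{-b^2}$.
\end{lemma}

\begin{proof}
We may assume that $s=s(y)\ge16\nu$. Let $\psi$ be the composite of the trace $E\to\F_q$ with a non-trivial additive character of $\F_q$, so that $\psi(\bar a)=\psi(a)$. For a $b\times b$ matrix $Z$ over $E$, let $S_Z$ be the average of $\psi\big(\sum_{i,j}Z_{ij}\omega_y(u_i,u_j)\big)$ over all rows $u\in R_y^b$. By Fourier inversion, the required proportion is at most $Q^{-b^2}\sum_Z|S_Z|$.

Expand $|S_Z|^2$ as an average over pairs $(u+v,v)$. By~\eqref{E:wall2}, the terms involving $v$ contribute the factor $\psi\big(\sum_j\omega_y(\Phi(u)_j,v_j)\big)$, where
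\[
\Phi\colon R_y^b\to R_y^b,\qquad \Phi(u)=uZ-\epsilon\,(yu)\overline{Z}^{\,T}.
\]
The average over $v$ vanishes unless $\Phi(u)=0$. Therefore $|S_Z|^2\le Q^{-\dim\operatorname{im}\Phi}$.

Let $z$ be the dimension of the image of $Z$ on $E^b$. We claim that $\dim\operatorname{im}\Phi\ge zs$. Suppose first that $E$ is a field. After changing coordinates in the domain and the codomain, we may write $\Phi(u)=uZ_1-(yu)Z_2$ with $Z_1=\operatorname{diag}(1_z,0)$. Restricting and projecting to the first $z$ coordinates gives a map $u\mapsto u-(yu)T$ on $R_y^z$. Over the algebraic closure we may take $T$ to be triangular. This map is then block triangular, with $z$ diagonal blocks of the form $1-ty$ acting on $R_y$, and each block has rank at least $s$. This proves the claim when $E$ is a field. In the linear case we apply the same argument to each component, noting that $y$ and its inverse transpose have the same value of $s$.

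If $z=j/2$, then $Z$ factors through $E^j$, so there are at most $Q^{2jb}$ such matrices $Z$. Since $2b\le s/8$, we conclude that
\[
\sum_Z|S_Z|\le\sum_{j\ge0}Q^{j(2b-s/4)}\le\sum_{j\ge0}Q^{-js/8}\le1+2Q^{-s/8}.\qedhere
\]
\end{proof}

\section{The case of small support}\label{S:small}

In this section $n\ge n_0$, and $g_0\in I$ satisfies $1\le\nu=r(g_0)\le n/10$. Let $x,x_1,x_2,\dots$ be independent uniformly random elements of $g_0^I$. Write $y_t=x_1\cdots x_t$ and $p_t(y)=\Prob(y_t=y)$, so that
\begin{equation}\label{E:rec}
p_t(y)=\Ex\,p_{t-1}(yx^{-1}).
\end{equation}
We prove the following result, which uses no character theory.

\begin{theorem}\label{T:flat}
If $k=\lfloor n/\nu\rfloor$, then $\sum_{y\in I}p_k(y)^2\le Q^{O(\nu^2)}/|I|$.
\end{theorem}

We begin by estimating the effect of removing one factor.

\begin{lemma}\label{L:step}
Let $y\in I$ and $r=r(y)$. Then $r(yx^{-1})=r+\nu-2h$ for some $h\in\{0,\frac12,1,\dots,\nu\}$. Each value of $h$ occurs with probability at most
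\[
\gamma\,\alpha(y)\,Q^{-h(n-r)-\nu(\nu+\eta)/2+18\nu\delta},\qquad\textup{where $\delta=\nu-h$.}
\]
\end{lemma}

\begin{proof}
Let $K=\ker(x-y)$, and put
\[
A=R_x\cap R_y\qquad\textup{and}\qquad B=(1-x)K=(1-y)K\le A.
\]
The kernel of $1-y$ on $K$ is $(R_x+R_y)^\perp$, which has dimension $n-r-\nu+\dim A$. As $\dim K=n-r(yx^{-1})$, we obtain the first assertion, with $2h=\dim A+\dim B$. It follows that $A$ and $B$ have codimensions at most $\delta$ and $2\delta$ in $R_x$, respectively. By (F2), $B$ contains a free module of rank $b=\max\{0,\nu-4\delta\}$. Moreover, $\omega_x$ and $\omega_y$ agree on $B$. Indeed, if $a=(1-x)v=(1-y)v$ and $a'\in B$, then both forms take the value $\beta(v,a')$ at $(a,a')$.

Write $x=zg_0z^{-1}$ with $z$ uniformly random in $I$, and let $u$ be the restriction of $z$ to $U=R_{g_0}$. By Lemma~\ref{L:embed}, $u$ is a uniformly random isometric embedding of $U$ in $V$. Its image is $R_x$, and it carries $\omega_{g_0}$ to $\omega_x$. Hence, if a given value $h$ occurs, there are submodules $B_0\le A_0\le U$ such that $\dim A_0\ge h$, the module $B_0$ is free of rank $b$, and
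\begin{equation}\label{E:cond}
u(A_0)\le R_y,\qquad \omega_y(ua,ua')=\omega_{g_0}(a,a')\quad\textup{for all $a,a'\in B_0$.}
\end{equation}
By (F2) there are at most $Q^{2\delta\nu}\cdot Q^{8\delta\nu}$ pairs $(A_0,B_0)$. Fix one of them, and choose $u$ first on $B_0$, then on a complement to $B_0$ in $A_0$, and then on a complement to $A_0$ in $U$. By Lemma~\ref{L:gram} and (F3), the number of homomorphisms $u\colon U\to V$ satisfying~\eqref{E:cond} is at most
\[
\alpha(y)\,Q^{rb-b^2}\cdot Q^{r(\dim A_0-b)}\cdot Q^{n(\nu-\dim A_0)}
\le\alpha(y)\,Q^{n\nu-h(n-r)-\nu^2+8\delta\nu},
\]
since $\nu^2-b^2\le8\delta\nu$. Multiply by the number of pairs, and divide by the number of embeddings given by Lemma~\ref{L:embed}.
\end{proof}

We compare $p_t$ with the following function on $I$. For $y\in I$ put $e=t\nu-r(y)$, and define
\[
F_t(y)=\begin{cases}Q^{-\varphi(r(y)+e/2)+12\nu e}&\textup{if $e\ge0$,}\\0&\textup{if $e<0$.}\end{cases}
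\]
Note that $F_0=p_0$.

\begin{lemma}\label{L:major}
For $t\ge1$ and $y\in I$ we have $\Ex\,F_{t-1}(yx^{-1})\le\gamma\,\alpha(y)F_t(y)$. Consequently
\begin{equation}\label{E:crude}
p_t\le2Q^{t\nu^2}F_t\qquad\textup{for $0\le t\le n$.}
\end{equation}
\end{lemma}

\begin{proof}
Put $r=r(y)$, $e=t\nu-r$ and $w=r+e/2$, and let $h$ and $\delta$ be as in Lemma~\ref{L:step}. Replacing $(t,y)$ by $(t-1,yx^{-1})$ replaces $e$ by $e-2\delta$, and $w$ by $w-h$. So only values with $2\delta\le e$ contribute to the expectation, and we may assume that $e\ge0$. Since $0\le h\le\nu$ and $\nu\ge1$,
\begin{align*}
\varphi(w)-\varphi(w-h)&=h(n-r)-\frac{he}{2}+\frac{h(h+\eta)}{2}\\
&\le h(n-r)-\frac{he}{2}+\frac{\nu(\nu+\eta)}{2}.
\end{align*}
Lemma~\ref{L:step} now gives
\[
\frac{\Ex\,F_{t-1}(yx^{-1})}{F_t(y)}\le\gamma\,\alpha(y)\sum_{h\,:\,2\delta\le e}Q^{-he/2-6\nu\delta}.
\]
If $e=0$, then the sum has a single term, equal to $1$. If $e\ge1$, then the term with $\delta=0$ is at most $2^{-1/2}$, and the remaining terms have sum at most $\sum_{j\ge1}2^{-3j}=1/7$. So the sum is always at most $1$. The bound~\eqref{E:crude} follows from~\eqref{E:rec} by induction, as $\alpha(y)\le Q^{\nu^2}$ and $\gamma^n\le2$.
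\end{proof}

We say that a time $t\ge1$ is \emph{bad} if $s(y_t)<t\nu/4$. The crude bound~\eqref{E:crude} is enough to show that late times are rarely bad.

\begin{lemma}\label{L:bad}
If $1\le t\le n/\nu$, then $\Prob(\textup{$t$ is bad})\le Q^{-t^2\nu^2/50+O(t\nu^2)}$.
\end{lemma}

\begin{proof}
Put $N=t\nu\le n$. We bound the probability that $r(y_t)=r$ and $s(y_t)=s$, where $r\le N$ and $s<N/4$. Let $e=N-r$. Since $n-r\ge e$,
\[
\varphi(r+e/2)-\varphi(r)=\frac{e(n-r)}{2}-\frac{e^2}{8}+\frac{\eta e}{4}\ge\frac{3e^2}{8}-\frac e4.
\]
Thus by~\eqref{E:crude}, each $y$ with $r(y)=r$ has $p_t(y)\le Q^{-\varphi(r)-3e^2/8+O(\nu N)}$. If $e\ge N/4$, then by Lemma~\ref{L:count}(a) the probability is at most $Q^{-3N^2/128+O(\nu N)}$. If $e<N/4$, then $r-s>N/2\ge r/2$, and by Lemma~\ref{L:count}(b) the probability is at most $Q^{-N^2/8+O(\nu N)}$. There are at most $(N+1)^2$ pairs $(r,s)$, and the lemma follows.
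\end{proof}

\begin{proof}[Proof of Theorem~$\ref{T:flat}$]
We first show that
\begin{equation}\label{E:cube}
\sum_{y\in I}F_k(y)^3\le Q^{-2\varphi(n)+O(\nu^2)}.
\end{equation}
Consider the elements with $r(y)=n-d\le k\nu$. As $0\le n-k\nu<\nu$, they have $e\le d$ and $r(y)+e/2=n-d'$, where $0\le d'\le(d+\nu)/2$. By Lemma~\ref{L:count}(a) and~\eqref{E:phi}, their contribution to the sum is at most $Q$ to the power
\[
-2\varphi(n)-\frac{d^2}{2}+\frac{3(d+\nu)^2}{8}+O(\nu d+\nu)
=-2\varphi(n)-\frac{d^2}{8}+O(\nu d+\nu^2).
\]
Summing over $d\ge0$ proves~\eqref{E:cube}.

We now decompose $p_k$ according to the last bad time. For $0\le T\le t\le k$, let $p_t^T(y)$ be the probability that $y_t=y$ and that $T$ is the last bad time in $\{1,\dots,t\}$, where $T=0$ means that there is none. Then $p_k=\sum_Tp_k^T$, and $p_T^T\le2Q^{T\nu^2}F_T$ by~\eqref{E:crude}. Let $t>T$. If $s(y)<t\nu/4$, then $p_t^T(y)=0$. Otherwise $p_t^T(y)=\Ex\,p_{t-1}^T(yx^{-1})$, and by~\eqref{E:alpha} we have $\alpha(y)\le\alpha_t$, where
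\[
\alpha_t=Q^{\nu^2}\quad\textup{for $t<64$},\qquad \alpha_t=1+2Q^{-t\nu/32}\quad\textup{for $t\ge64$}.
\]
Since $\prod_{t\ge1}\alpha_t\le Q^{O(\nu^2)}$, Lemma~\ref{L:major} and induction on $t$ give
\[
p_k^T\le Q^{T\nu^2+O(\nu^2)}F_k.
\]
Also $\sum_yp_k^T(y)\le\Prob(\textup{$T$ is bad})$ for $T\ge1$. By the Cauchy--Schwarz inequality, Lemma~\ref{L:bad} and~\eqref{E:cube},
\begin{align*}
\sum_yp_k^T(y)^2&\le\Big(\sum_yp_k^T(y)\Big)^{1/2}\Big(\sum_yp_k^T(y)^3\Big)^{1/2}\\
&\le Q^{-\varphi(n)-T^2\nu^2/100+O((T+1)\nu^2)}.
\end{align*}
Take square roots and sum over $T\ge0$. The triangle inequality then gives $\sum_yp_k(y)^2\le Q^{-\varphi(n)+O(\nu^2)}$, as required.
\end{proof}

\begin{remark}
Let $g\in G$ have support $\nu\le n/10$. By~\eqref{E:scalar}, \eqref{E:fourier} and Theorem~\ref{T:flat}, we have $\chi(1)|\rho_\chi(g)|^{\lfloor n/\nu\rfloor}\le Q^{O(\nu^2)}$. The degrees of non-trivial characters are exponentially large in $n\log q$, see~\cite{LaSe}. So for $\nu=o(\sqrt n)$ we have already proved~\eqref{E:LT} with $\sigma=1-o(1)$, without using~\cite{GLT1,GLT2,LT}.
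\end{remark}

\section{The general case}\label{S:general}

In this section we deduce Theorems~\ref{T:main} and~\ref{T:char} from the following bound on a character sum.

\begin{theorem}\label{T:sum}
There are absolute constants $C,c>0$ such that, if $g\in G$ has support $\nu\ge1$ and $N$ is a real number with $N\ge n+C\nu$, then
\[
\sum_{1\ne\chi\in\Irr(G)}\chi(1)^2|\rho_\chi(g)|^{2N/\nu}\le q^{-c(N-n)}.
\]
\end{theorem}

We need the notion of level, due to Guralnick, Larsen and Tiep. They attach to $G$ a character $\Theta$, which is a reducible Weil character, or a sum of two characters of this kind, of $G$ or of a linear or unitary group containing $G$. If $\tau(y)$ denotes the number of vectors of the natural module fixed by $y$, then
\begin{equation}\label{E:theta}
|\Theta(y)|\le2\tau(y)\qquad\textup{for all $y\in G$.}
\end{equation}
The \emph{level} of $\chi\in\Irr(G)$ is the least $\ell\ge0$ such that $\chi$ is a constituent of $\Theta^\ell$. Lower bounds for $\chi(1)$ in terms of the level are proved in~\cite{GLT1} for the linear and unitary cases, and in~\cite{GLT2} for the symplectic and orthogonal cases. We use only the following weak form of them: there is an absolute constant $c_0>0$ such that, for $n\ge n_0$,
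\begin{equation}\label{E:level}
\chi(1)\ge Q^{c_0\ell n}\qquad\textup{for every $\chi\in\Irr(G)$ of level $\ell$.}
\end{equation}

\begin{lemma}\label{L:level}
Let $n\ge n_0$, let $g\in G$ have support $\nu$ with $1\le\nu\le n/10$, and put $k=\lfloor n/\nu\rfloor$. Then for each $\ell\ge1$,
\[
\sum_{\chi\textup{ of level }\ell}\chi(1)^2|\rho_\chi(g)|^{2k}\le Q^{O(\ell\nu)}.
\]
\end{lemma}

\begin{proof}
Let $y$ be a product of $k$ independent random elements of $g^G$, and let $f$ be its density, as in~\eqref{E:fourier}. Write $g=\lambda g_0$ as in~\eqref{E:scalar}. Since $g^G=g^I$, the element $\lambda^{-k}y$ has distribution $p_k$. Hence $\|f\|\le Q^{O(\nu^2)}$ by Theorem~\ref{T:flat}. If $\ell\ge\nu$, then the lemma follows from~\eqref{E:fourier}.

Suppose that $\ell<\nu$. For $1\le j\le2\nu$, the quantity $\|\tau^j\|^2$ is the number of $G$-orbits on $2j$-tuples of vectors of the natural module. By Witt's theorem, the $I$-orbit of a tuple is determined by the linear relations among its entries and the values of the forms on them. As $|I:G|\le Q^2$, it follows from~\eqref{E:theta} that
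\begin{equation}\label{E:moment}
\|\Theta^j\|\le2^j\|\tau^j\|\le Q^{O(j^2)}.
\end{equation}
Let $\chi$ have level $\ell$ and put $m=\lceil\nu/\ell\rceil$, so that $\nu\le\ell m\le2\nu$. The character $\chi^m$ is contained in $\Theta^{\ell m}$, and so $\|\chi^m\|\le Q^{O(\nu^2)}$. By~\eqref{E:fourier} and the inequalities of Jensen and Cauchy--Schwarz,
\[
\big|\chi(1)\rho_\chi(g)^k\big|^m=|\Ex\,\chi(y)|^m\le\Ex\,|\chi(y)|^m\le\|f\|\,\|\chi^m\|\le Q^{O(\nu^2)}.
\]
Thus each term of the sum is at most $Q^{O(\nu^2/m)}\le Q^{O(\ell\nu)}$. By~\eqref{E:moment}, the number of terms is at most $\|\Theta^\ell\|^2\le Q^{O(\ell^2)}\le Q^{O(\ell\nu)}$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{T:sum}$]
Suppose first that $n\ge n_0$ and $\nu\le n/10$, and put $k=\lfloor n/\nu\rfloor$. If $\chi$ has level $\ell$, then $|\rho_\chi(g)|\le Q^{-\sigma c_0\ell\nu}$ by~\eqref{E:LT} and~\eqref{E:level}. Since $N/\nu\ge k+(N-n)/\nu$, Lemma~\ref{L:level} shows that the sum in the theorem is at most
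\[
\sum_{\ell\ge1}Q^{O(\ell\nu)-2\sigma c_0\ell(N-n)}.
\]
If $C$ is large enough, this is at most $q^{-\sigma c_0(N-n)}$.

In the remaining cases $\nu\ge n/n_0$, so $N\ge Cn/n_0$. If $C$ is large enough, then~\eqref{E:LT} shows that each term is at most $\chi(1)^{2-2\sigma N/n}\le\chi(1)^{-\sigma N/n}$. There are at most $q^{O(n)}$ terms by~\cite{LP}, and by~\cite{LaSe} each non-trivial $\chi$ has $\chi(1)\ge q^{c_1n}$ for an absolute constant $c_1>0$. So the sum is at most $q^{O(n)-\sigma c_1N}$, which is at most $q^{-\sigma c_1N/2}$ if $C$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{T:char}$]
The case $\nu=0$ is trivial. Otherwise take $N=n+C\nu$ in Theorem~\ref{T:sum}, and note that each term of the sum is at most $1$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{T:main}$]
(a) The weights $\nu_i/N$ have sum $1$. By~\eqref{E:fourier}, H\"older's inequality and Theorem~\ref{T:sum},
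\[
\|f-1\|^2\le\prod_i\Big(\sum_{\chi\ne1}\chi(1)^2|\rho_\chi(g_i)|^{2N/\nu_i}\Big)^{\nu_i/N}\le q^{-c(N-n)}.
\]
After halving $c$, this proves (a) for $G$. Passing to $G/Z(G)$ cannot increase $\Delta$.

(b) By~\eqref{E:scalar}, there is a central element $\lambda\in I$ such that $x_1\cdots x_k$ always lies in the set
\[
S=\{y\in G\colon r(\lambda^{-1}y)\le N\}.
\]
Put $d=n-N$. By Lemma~\ref{L:count}(a) and~\eqref{E:phi}, we have $|S|=O(Q^{\varphi(n)-d(d-1)/2})$. Hence $S\,Z(G)$ is a proportion $O(Q^{3-d(d-1)/2})$ of $G$. This proves (b) for both $G$ and $G/Z(G)$.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{C:cutoff}$]
Apply Theorem~\ref{T:main} with $N=k\nu$, and take $C_\eps$ large. If $k\ge n/\nu+C_\eps-1$, then $\Delta\le\eps$ by part (a). If $0\le k<n/\nu-C_\eps$, then $\nu<n/2$ and $n-N>C_\eps$, so $\Delta>\eps$ by the argument for part (b).
\end{proof}

\section{The linear and unitary cases}\label{S:GL}

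In this section we prove Theorem~\ref{T:GL}. Let $\bH=\GL_n(\overline{\F}_q)$, and let $F$ be a Frobenius map such that $H=\bH^F$ is $\GL_n(q)$ or $\GU_n(q)$. Put $\xi=1$ or $\xi=-1$, respectively. We fix $g\in H$ of support $\nu$, and let $m=n-\nu$ be the dimension of its largest eigenspace. We refer to~\cite{DM} for Lusztig induction $R_\bL^\bH$.

For a Levi subgroup $\bL$ of $\bH$ with blocks of sizes $n_1,\dots,n_b$, put
\[
D(\bL)=\sum_{a<a'}n_an_{a'}\qquad\textup{and}\qquad M(\bL)=\frac{n!}{n_1!\cdots n_b!}.
\]
Since $2D(\bL)=n^2-\sum n_a^2\ge n(n-\max n_a)$, we have
\begin{equation}\label{E:MD}
b-1\le n-\max n_a\le\frac{2D(\bL)}{n}\qquad\textup{and}\qquad M(\bL)\le n^{2D(\bL)/n}.
\end{equation}
The dimension inequality at the end of the following proof is analogous to the one obtained for Levi subgroups of $\GL_n$ in~\cite{BLST}.

\begin{lemma}\label{L:RLG}
Let $\bL$ be an $F$-stable Levi subgroup of $\bH$, and let $\theta$ be a linear character of $\bL^F$ of order prime to $q$. Then
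\[
|R_\bL^\bH(\theta)(g)|\le M(\bL)^2\,q^{mD(\bL)/n}.
\]
\end{lemma}

\begin{proof}
Let $g=su$ be the Jordan decomposition, and let $\bC=C_\bH(s)$. The character formula~\cite[Proposition~12.2]{DM} gives
\[
R_\bL^\bH(\theta)(g)=\sum_x\theta(x^{-1}sx)\,R^\bC_{\bC\cap x\bL x^{-1}}(1)(u),
\]
where $x^{-1}sx$ runs over representatives of the $\bL^F$-classes in $s^H\cap\bL^F$. Such a class is determined by the way in which the eigenvalues of $s$ are distributed among the blocks of $\bL$. So there are at most $M(\bL)$ terms.

Fix $\bL'=\bC\cap x\bL x^{-1}$, and let $W'\le W$ be the Weyl groups of $\bL'$ and $\bC$. Then $R^\bC_{\bL'}(1)(u)$ is the average, over $w\in W'$, of the Green functions of $\bC$ at $u$ for the tori of type $w$. The group $\bC$ is a product of general linear groups. By~\cite{HS,Kaw}, these Green functions are the traces of $Fw$ on the cohomology of the variety $\mathcal B_u$ of Borel subgroups of $\bC$ containing $u$. Here the odd cohomology vanishes, the eigenvalues of $Fw$ on $H^{2i}(\mathcal B_u)$ have absolute value $q^i$, and $H^*(\mathcal B_u)$ is a transitive permutation module for $W$. Therefore
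\[
|R^\bC_{\bL'}(1)(u)|\le P(q),\qquad\textup{where}\quad P(X)=\sum_i\dim H^{2i}(\mathcal B_u)^{W'}X^i,
\]
and $P(1)\le|W:W'|\le M(\bL)$. It remains to show that $\deg P\le mD(\bL)/n$.

Applying the same formula to split forms shows that $P$ is the polynomial that counts $u$-stable flags of type $\bL'$. Such a flag consists of a chain of $b$ subspaces in each eigenspace of $s$, and the $a$th quotients of these chains have total dimension $n_a$. For a unipotent matrix of Jordan type $\mu$, the number of invariant subspaces of type $\pi$ is zero unless $\pi\subseteq\mu$, and is then a polynomial in the field size of degree $\sum_i\pi_i'(\mu_i'-\pi_i')$, where primes denote conjugate partitions. This is Birkhoff's formula, see~\cite{Butler}. Applying it at each step of each chain gives
\[
\deg P=\sum_i\sum_{a<a'}n_{ia}n_{ia'}
\]
for some matrix $(n_{ia})$ of non-negative integers with column sums $n_a$. Its rows are indexed by the parts of the partitions $\mu'$, taken over all eigenspaces of $s$, and its row sums $m_i$ are these parts. In particular $1\le m_i\le m$. By the Cauchy--Schwarz inequality, $\sum_in_{ia}^2/m_i\ge n_a^2/n$ for each $a$. Hence
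\begin{align*}
2\deg P=\sum_im_i\Big(m_i-\sum_a\frac{n_{ia}^2}{m_i}\Big)
&\le m\sum_i\Big(m_i-\sum_a\frac{n_{ia}^2}{m_i}\Big)\\
&\le m\Big(n-\sum_a\frac{n_a^2}{n}\Big)=\frac{2mD(\bL)}{n}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{T:GL}$]
We may assume that $\chi(1)>1$ and $\nu>6\log_2n+11$. We use the description of $\Irr(H)$ due to Green and to Lusztig and Srinivasan~\cite{LuSr}, see also~\cite[Chapter~15]{DM}. There is an $F$-stable Levi subgroup whose group of fixed points is a product of linear or unitary groups, of dimensions $|\lambda_i|$ and with field parameters $q^{d_i}$, for certain partitions $\lambda_i$. This product has a linear character $\theta$ of order prime to $q$ such that
\[
\chi=\pm\frac1{|W|}\sum_{w\in W}\phi(w)\,R_{\mathbf T_w}^\bH(\theta).
\]
Here $W=\prod_iS_{|\lambda_i|}$, and $\phi$ is the irreducible character of $W$ labelled by the~$\lambda_i$.

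Let $n_1,\dots,n_b$ be the parts of the $\lambda_i$, where those of $\lambda_i$ are repeated $d_i$ times, and put $D=\sum_{a<a'}n_an_{a'}$. The Jacobi--Trudi identity~\cite[I.3 and I.7]{Mac} writes $\phi$ as a signed sum of at most $b!$ permutation characters on the cosets of Young subgroups, whose partitions dominate the $\lambda_i$. Hence $\chi$ is a signed sum of at most $b!$ virtual characters $R_\bL^\bH(\theta)$, each with $D(\bL)\le D$. By~\eqref{E:MD} we have $b!\le n^{b-1}\le n^{2D/n}$. So Lemma~\ref{L:RLG} and~\eqref{E:MD} give
\begin{equation}\label{E:value}
|\chi(g)|\le n^{6D/n}q^{mD/n}\le q^{(m+6\log_2n)D/n}.
\end{equation}

On the other hand, the hook formula for the degree is
\[
\chi(1)=q^D\prod_{j=1}^n\big(1-(\xi q)^{-j}\big)\prod_i\prod_h\big(1-(\xi q)^{-d_ih}\big)^{-1},
\]
where $h$ runs over the hook lengths of $\lambda_i$. The first product exceeds $1/4$. The hook lengths in a row are distinct, and $\prod_{h\ge1}(1+2^{-h})<3$. Therefore $\chi(1)\ge q^D/(4\cdot3^b)$. As $\chi(1)>1$ we have $b\ge2$, so $b\le4D/n$ by~\eqref{E:MD}, and $4\cdot3^b\le6^b\le2^{11D/n}$. Thus $\chi(1)\ge q^{(n-11)D/n}$. Since $m+6\log_2n<n-11$, it follows from~\eqref{E:value} that
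\[
|\chi(g)|\le\chi(1)^{(m+6\log_2n)/(n-11)}\le\chi(1)^{(m+6\log_2n+11)/n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{C:two}$]
Let $\nu_i$ be the support of $g_i$. Let $\phi\in\Irr(G)$, and choose $\chi\in\Irr(H)$ lying over $\phi$. By Clifford's theorem, $\Ex\,\rho_\phi(x_i)=\rho_\chi(g_i)$ and $\chi(1)\ge\phi(1)$. Apply Theorem~\ref{T:char} to $\phi$ if $\nu_i\le\sqrt n$, and Theorem~\ref{T:GL} to $\chi$ otherwise. In both cases
\[
|\Ex\,\rho_\phi(x_i)|\le\phi(1)^{-(1-o(1))\nu_i/n},
\]
where the term $o(1)$ depends only on $n$. By the argument for~\eqref{E:fourier}, for large $n$ the density $f$ of $x_1\cdots x_k$ satisfies
\[
\|f-1\|^2=\sum_{\phi\ne1}\phi(1)^2\prod_i|\Ex\,\rho_\phi(x_i)|^2\le\sum_{\phi\ne1}\phi(1)^{-\eps}.
\]
For fixed $\eps>0$, the last sum tends to $0$ as $n\to\infty$, uniformly in $q$, by a theorem of Liebeck and Shalev~\cite[Theorem~1.2]{LS05}.
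\end{proof}

\end{document}
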